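\documentclass[11pt]{article}

\usepackage{amsmath, amsfonts, amssymb}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{section}

\newcommand{\ra}{{\:\longrightarrow\:}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\tX}{{\tilde X}}
\newcommand{\db}{\overline\partial}
\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\LARGE\bf Locally conformally K\"ahler manifolds\\[3mm] of non-negative Kodaira dimension}\\[6mm]
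\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Hermitian metric is locally conformally K\"ahler (LCK) if near each point it is conformal to a K\"ahler metric. We show that a compact non-K\"ahler LCK manifold of dimension $n$ which carries a non-zero pluricanonical form has algebraic dimension $n-1$. It is obtained from a quasi-regular Vaisman manifold ({\em i.e.} one which is fibred in elliptic curves over a projective orbifold) by a modification over finitely many points. This extends to LCK manifolds of any dimension the description of non-K\"ahler surfaces outside class VII, due to Kodaira and Belgun. As a consequence, a compact LCK manifold of non-negative Kodaira dimension is of K\"ahler type if and only if its first Betti number is even.
\end{abstract}

\section{Introduction and statement of results}

Let $X$ be a compact connected complex manifold of dimension $n\geq 2$. A Hermitian form $\omega$ on $X$ is {\em locally conformally K\"ahler} (LCK) if
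$$d\omega=\theta\wedge\omega,\qquad d\theta=0.$$
It is {\em globally conformally K\"ahler} (GCK) when the Lee form $\theta$ is exact, and {\em strict} otherwise. In the strict case $X$ has no K\"ahler metric \cite{va}. Let $p:\tX\ra X$ be the smallest cover on which $\theta$ is exact, let $\Gamma$ be its deck group, and write $p^*\theta=-d\phi$. Then $\Omega=e^\phi p^*\omega$ is K\"ahler, and there is an injective character $\chi:\Gamma\ra\R^+$ with
\begin{equation}\label{ch}
\gamma^*\Omega=\chi(\gamma)\,\Omega,\qquad \phi\circ\gamma=\phi+\log\chi(\gamma).
\end{equation}

A strict LCK metric with parallel Lee form is called {\em Vaisman}. The first Betti number is then odd, and the fields $\theta^\sharp, J\theta^\sharp$ span a holomorphic foliation to which all subvarieties of positive dimension are tangent \cite{ts}. The manifold is {\em quasi-regular} when the leaves are compact. They are then elliptic curves, and the leaf space is a projective orbifold. We refer to \cite{book} for these facts and for the other standard examples: Hopf, Kato and Oeljeklaus--Toma manifolds.

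For surfaces, the Kodaira dimension $\kappa$ separates the examples. Kodaira proved that a non-K\"ahler surface with $\kappa\geq0$ is elliptic (see \cite{bhpv}), and Belgun \cite{be} showed that its minimal model is Vaisman. The remaining surfaces form class VII.

In higher dimensions, one has structure theorems for LCK manifolds which are already known to be fibred. Ornea, Parton and Vuletescu \cite{opv} asked when a compact LCK manifold admits a holomorphic submersion. They showed that a submersion with a positive-dimensional K\"ahler fibre makes it GCK or, up to finite covers, Vaisman. Strict LCK manifolds of algebraic dimension $a(X)=n-1$ are bimeromorphic to isotrivial elliptic fibrations \cite{apv,ovv26}, and products are never strict LCK \cite{st}. The canonical bundle has been studied for special classes, for instance for Vaisman manifolds in \cite{ovt} and, when its Bott--Chern class vanishes, in \cite{bo}.

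Here we assume no fibration. We show that one pluricanonical form is enough to produce it.

\head{Theorem.} {\em Let $X$ be a compact strict LCK manifold of dimension $n\geq2$ with $\kappa(X)\geq0$. Then $a(X)=n-1$. Moreover, there are a quasi-regular Vaisman manifold $Y$ and a holomorphic map $X\ra Y$ which is an isomorphism over the complement of a finite subset of $Y$.}

\medskip

Nothing is assumed on the rank of $\Gamma$, on the existence of a potential, or on the zero divisor of the form. The modification cannot be avoided, since blowing up points preserves both $\kappa$ and the LCK condition (see \cite{ovv13}). Nor can the hypothesis be weakened to semipositivity of $K_X$, as the Inoue surfaces show.

The first consequence describes all fibrations of such manifolds.

\head{Corollary 1.} {\em Let $X$ be as in the Theorem. Every surjective holomorphic map $X\ra B$ with positive-dimensional fibres factors meromorphically through the elliptic fibration of $Y$. In particular, $B$ is Moishezon.}

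\medskip

Vaisman \cite{va} expected a compact LCK manifold whose Betti numbers in odd degrees are even to be of K\"ahler type. This fails in general \cite{ot}, but every counterexample has $\kappa=-\infty$:

\head{Corollary 2.} {\em A compact LCK manifold with $\kappa\geq0$ is of K\"ahler type if and only if its first Betti number is even.}

\head{Corollary 3.} {\em Let $X$ be as in the Theorem. If $K_X$ is nef, or if $X$ contains no rational curve, then $X$ is a quasi-regular Vaisman manifold.}

\medskip

The main difficulty is to construct meromorphic functions. From the pluricanonical form we obtain a closed holomorphic $(n-1)$-form on $\tX$, with coefficients in a line bundle. This step is related to the hard Lefschetz theorem of \cite{dps}. The $(n-1)$-form gives a Schwarz lemma for plurisubharmonic (psh) functions. A concentration of Monge--Amp\`ere mass, in the spirit of \cite{de93}, then gives a weight for $L^2$ estimates on $\tX$. The resulting holomorphic forms are made automorphic by the Fourier--Laplace transform, as used on periodic ends in \cite{ta}. Finally, the pluricanonical form is used a second time, to show that the fibres of the algebraic reduction are curves.

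We rely on the following recent result, proved independently by Pan, Sheng and You \cite{psy} and by Gentili and Otiman \cite[Theorem 1.1]{go}: {\em on a compact LCK manifold, the Bott--Chern class of $d^c\theta$ contains a positive current.} The classical tools, labelled (A1)--(C2), are stated in the Appendix.

\section{Proof of the Theorem}

We begin with notation, and then prove five lemmas. Throughout, $X$ is as in the Theorem and $dd^c=2i\partial\db$. We fix a smooth non-decreasing function $\lambda:\R\ra[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

The forms $d\phi$ and $dd^c\phi=d^c\theta$ descend to $X$. By the result just quoted, there is a function $w\geq0$ on $X$ such that
\begin{equation}\label{u}
u=\phi-w\quad\text{is psh on }\tX.
\end{equation}
As $-w$ is quasi-psh, $w$ lies in $L^r(X)$ for every finite $r$.

After a conformal change, $\omega$ is Gauduchon. Stokes' formula gives
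\begin{equation}\label{deg}
\int_Xdd^c\phi\wedge\omega^{n-1}=(n-1)\int_Xd\phi\wedge d^c\phi\wedge\omega^{n-1}>0.
\end{equation}
So the $dd^c$-lemma fails, and $X$ is not Moishezon. Also, for each $m$ there is $C_m$ such that
\begin{equation}\label{van}
0\neq f\in H^0(\tX,mK_\tX),\quad |\gamma^*f|=\chi(\gamma)^x|f|\ \text{ for all }\gamma\qquad\Longrightarrow\qquad x\geq-C_m.
\end{equation}
Indeed, $\log|f|^2_\omega-2x\phi$ is a function on $X$ whose $dd^c$ is at least $-C\omega-2x\,dd^c\phi$, and one integrates against $\omega^{n-1}$.

To treat all ranks of $\Gamma$ at once, we use the manifold $\cX=X\times\R$, with coordinate $t$ on $\R$. It is foliated by the images of the maps
$$\iota_s:\tX\ra\cX,\qquad \iota_s(x)=(p(x),\phi(x)+s),\qquad s\in\R.$$
On $\cX$, the operators $d,\partial,\db$ and the word psh always refer to the leaves. Thus $d=d_X+d\phi\wedge\partial_t$, and $e^t\omega$ is K\"ahler on the leaves; we denote it again by $\Omega$. Measures on the leaves are integrated against the transverse measure $ds$. For forms of top degree this is $\int_\R\int_X(\cdot)\,dt$. Stokes' formula for compact supports holds by a partition of unity.

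Fix $0\neq\eta\in H^0(X,mK_X)$, with zero divisor $\Delta$, and put $X^\circ=X\setminus\Delta$. Give $N=(m-1)K_X$ the singular metric $|\eta|^{-2(m-1)/m}$, which is flat on $X^\circ$. Then $\eta$ is a square integrable $N$-valued $n$-form. For $N$-valued forms, $d$ is the flat unitary connection and $a\wedge\bar b$ is the scalar form defined by the metric. For $(n,0)$-forms we write $(a,b)=i^{n^2}a\wedge\bar b$ and $|a|^2=(a,a)$.

We also need a complete LCK metric on $X^\circ$. Let $L=-\log\|\eta\|^2$ for a smooth norm, scaled so that $L\geq e$, and let $G(L)=1/\log L$. Set
$$\Omega'=\Omega+\epsilon\,dd^c\big(e^\phi G(L)\big),\qquad \omega'=e^{-\phi}\Omega'.$$
Here $dd^cL$, $G$ and $G'$ are bounded, and $G''\geq(L\log L)^{-2}\geq G'^2$. By the Cauchy--Schwarz inequality, for small $\epsilon>0$,
$$2\omega'\geq\omega+\epsilon\,(L\log L)^{-2}dL\wedge d^cL.$$
Hence the functions $\beta_j=1-\lambda(j^{-1}\log\log L-1)$ have compact support in $X^\circ$, tend to $1$, and satisfy $\sup|d\beta_j|_{\omega'}\to0$. Note that $\Omega'$ has continuous local potentials, also at the points of $\Delta$.

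\head{Lemma 1.} {\em There is a polynomial $\sigma=\sum t^j\sigma_j$, whose coefficients are smooth $N$-valued $(n-1,0)$-forms on $X^\circ$, square integrable for $\omega'$, such that $d\sigma=0$ on $X^\circ\times\R$ and $\int_X(\partial\phi\wedge\sigma,\eta)$ is a non-zero constant.}

\head{Proof.} All norms are taken for $\omega'$. Let $\cH$ be the Hilbert space of $N$-valued $(n,0)$-forms $f$ on $X^\circ$ with $f,\db f\in L^2$.

The inclusion $\cH\subset L^2$ is compact. To see this, fix $\delta>0$. Cover $X$, with multiplicity bounded independently of $\delta$, by balls on which $\Omega'$ has a potential of oscillation at most $\delta$, and whose halves still cover $X$. On each ball, (B1) writes $f$ as a holomorphic form plus a form $f'$ with $\|f'\|^2\leq C\delta\|\db f\|^2$. By (B2), the holomorphic parts are relatively compact on the half balls. So the unit ball of $\cH$ is within $C\sqrt\delta$ of a relatively compact subset of $L^2$, for every $\delta$.

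For $z\in\C$, consider the operators
$$A(z)=\db+z\,\db\phi\wedge\ :\ \cH\ra L^2,\qquad B(z)=A(-\bar z)^*A(1+z):\ \cH\ra\cH.$$
All products $A(z')^*A(z)$ differ from the identity by a compact operator, and $B(z)$ is holomorphic in $z$. If $A(z)f=0$, then $e^{z\phi}f$ extends to a holomorphic $m$-canonical form on $\tX$. By \eqref{van} and (B5), $A(z)$ is therefore injective outside a discrete set. On the line $\Re z=-\frac12$ we have $B(z)=A(1+z)^*A(1+z)$. Hence $B(z)$ is invertible somewhere, and $B(z)^{-1}$ is meromorphic.

Let $\eta^\sharp\in\cH$ represent the functional $g\mapsto\langle\eta,g\rangle_{L^2}$. Define a meromorphic family of square integrable $(n-1,0)$-forms by
$$\omega'\wedge\tau(z)=A(1+z)B(z)^{-1}\eta^\sharp.$$
Then $\langle\omega'\wedge\tau(z),A(-\bar z)g\rangle=\langle\eta,g\rangle$ for all $g\in\cH$. The left side is a constant times $\int\tau(z)\wedge\bar{A(-\bar z)g}$. Taking first $g$ with compact support and then $g=\eta$, we get a constant $c\neq0$ with
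\begin{equation}\label{tau}
\partial\big(e^{zt}\tau(z)\big)=c\,e^{zt}\eta,\qquad z\int_X(\partial\phi\wedge\tau(z),\eta)=c\,\|\eta\|^2.
\end{equation}
Moreover $e^{(1+z)t}\omega'\wedge\tau(z)$ is $\db$-exact and $e^t\omega'$ is closed, so $\omega'\wedge\db(e^{zt}\tau(z))=0$. Put
$$\sigma=\Res_{z=0}\,e^{zt}\tau(z).$$
This is a polynomial in $t$, and
$$\partial\sigma=0,\qquad \omega'\wedge\db\sigma=0,\qquad \int_X(\partial\phi\wedge\sigma,\eta)=c\,\|\eta\|^2.$$
The first two equations form a system with injective symbol, so the $\sigma_j$ are smooth.

It remains to see that $d\sigma=0$. We have $d\sigma=\sum t^j\Xi_j$, where
$$\Xi_j=d\sigma_j+(j+1)\,d\phi\wedge\sigma_{j+1}$$
is primitive of type $(n-1,1)$. Suppose, by descending induction, that $\Xi_{j+1}=0$. Then $d\phi\wedge\sigma_{j+1}$ and $\Xi_j$ are closed, and
$$\Xi_j\wedge\bar\Xi_j=d\big(\sigma_j\wedge\bar\Xi_j\pm(j+1)\,d\phi\wedge\sigma_{j+1}\wedge\bar\sigma_j\big).$$
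By the Hodge--Riemann relations, the left side is a non-zero constant times $|\Xi_j|^2\omega'^n$. Multiplying by $\beta_k^2$ and integrating gives
$$\|\beta_k\Xi_j\|^2\leq C\sup|d\beta_k|\cdot\|\sigma_j\|\big(\|\beta_k\Xi_j\|+\|\sigma_{j+1}\|\big).$$
Letting $k\to\infty$, we find $\Xi_j=0$. \qed

The central step is the following ``Schwarz lemma''. Let $\cP$ be the set of bounded upper semicontinuous functions $F$ on $\cX$ which are non-decreasing in $t$ and $\Omega$-psh on every leaf. For $F\in\cP$, put $S_F(t)=\max_XF(\cdot,t)$.

\head{Lemma 2.} {\em There is a constant $C_0$ such that every $F\in\cP$ with $F\leq0$ and $S_F(0)=-2$ satisfies $S_F(t+1)-S_F(t)\leq C_0$ for all $t\in\R$.}

\head{Proof.} {\em Step 1: a Harnack inequality.} There is an integer $b$, depending only on $(X,\omega)$, such that for all finite $K,r\geq1$,
\begin{equation}\label{harn}
F\in\cP,\quad F\leq0\text{ on }\{t\leq b\}\qquad\Longrightarrow\qquad\|F\|_{L^r(X\times[-K,2])}\leq C_{K,r}\big(1+|S_F(0)|\big).
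\end{equation}
Indeed, let $F(x_0,0)=S_F(0)$, so that $F(x_0,t)\geq S_F(0)$ for all $t\geq0$. Start from any point of $X\times[-K,2]$. Lift to its leaf a short path to $x_0$, followed by a short loop with $\chi>1$, repeated until $t\geq0$. The length of this path is bounded in terms of $K$, and $t$ is bounded above on it independently of $K$. Now apply (A1) along a chain of balls.

\medskip
{\em Step 2: integration by parts.} Take $\sigma$ from Lemma 1. It is holomorphic on the leaves, and square integrable for $\omega\leq2\omega'$. The form $T=i^{(n-1)^2}\sigma\wedge\bar\sigma$ is smooth, positive and closed on $X^\circ\times\R$. By (B2), it is a polynomial in $t$ with coefficients in $L^{1+\epsilon}(X)$ for some $\epsilon>0$. For a function $v$ write
$$Dv=\partial v\wedge\sigma,\qquad\text{so that}\qquad dv\wedge d^cv'\wedge T=2\Re(Dv,Dv').$$

Let $v$ be locally bounded and $\Omega$-psh. Let $\Theta\geq0$ have compact support in $\cX$ and be a smooth function of $t$ and of finitely many such functions. We claim that $Dv\in L^2_{\rm loc}(\cX)$ and
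\begin{equation}\label{ibp}
2\Re\int(D\Theta,Dv)\leq\int\Theta\,\Omega\wedge T,
\end{equation}
and that the right side may be replaced by $0$ if $v$ is psh. For the test function $\beta_j^2\Theta$, this is the weak form of $(\Omega+dd^cv)\wedge T\geq0$. On bounded intervals of $t$ we have $\int|D\beta_j|^2\to0$. The test functions $\beta_j^2\nu(t)^2e^v$, with $\nu$ a cut-off, show that $Dv\in L^2_{\rm loc}$. One can then let $j\to\infty$ for any $\Theta$.

The function $U=t-w$ is psh by \eqref{u}, and $DU=\partial u\wedge\sigma$ is a polynomial in $t$. It is not zero. To prove this, put $\rho=1-\lambda$ and $\Theta=\lambda(U)\rho(t-R)$. As $\sigma\wedge\bar\eta$ is closed, the same cut-offs give $\int(D\Theta,\eta)=0$. If $DU=0$, this reads
$$\int\lambda(t-w)\,\rho'(t-R)\,(\partial\phi\wedge\sigma,\eta)=0.$$
The volume of $\{w\geq R-1\}$ decays faster than any power of $R$. So, as $R\to\infty$, the left side tends to $-\int_X(\partial\phi\wedge\sigma,\eta)\neq0$, a contradiction.

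The $t$-derivatives of $\sigma$ are also closed. Replacing $\sigma$ by one of them, we assume from now on that $DU$ is non-zero and independent of $t$. Then $\mu=|DU|^2$ is a non-zero absolutely continuous measure on $X$, finite on each set $\{w\leq K\}$, and \eqref{ibp} still holds.

\medskip
{\em Step 3: the estimate in the mean.} Let $F$ be as in the statement. We show that
\begin{equation}\label{flux}
\int_{\{w\leq K\}}\big(F(x,\tau+K)-F(x,\tau-K)\big)\,d\mu(x)\leq C_K\qquad\text{for }\tau\leq-K,
\end{equation}
with $C_K$ independent of $F$ and $\tau$.

Let $\nu$ be supported in $[-1,2]$ and equal to $1$ on $[0,1]$. Apply \eqref{ibp} with $\Theta=\nu(t)^2/(1-v)$, for $v=F$ and for $v=\max(U,-k)-2$, and let $k\to\infty$. This bounds the first two terms in
\begin{equation}\label{cacc}
\int_{X\times[0,1]}\left(\frac{|DF|^2}{(1+|F|)^2}+\frac{|DU|^2}{(1+w)^2}+(1+|F|+w)^4\,\Omega\wedge T\right)\leq C.
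\end{equation}
The third is bounded by \eqref{harn} and H\"older's inequality.

Let $\vartheta:\R\ra[0,1]$ be smooth and vanish near $-\infty$, with $\vartheta'$ compactly supported and $0\leq\vartheta'\leq1$. Apply \eqref{ibp} twice:
\begin{itemize}
\item with $v=F$ and $\Theta=\rho(t)\vartheta(U)$;
\item with the psh function $v=\max(U,-k)$, $k\gg0$, and $\Theta=-\rho(t)F\vartheta'(U)$.
\end{itemize}
When we add the two inequalities, the terms in $(DF,DU)$ cancel, and
$$-\int\rho F\,\vartheta''(U)\,|DU|^2\leq\frac12\int_{\{t\leq1\}}\Omega\wedge T+\int|(D\rho,DF)|+\int|F|\,|(D\rho,DU)|.$$
The first integral on the right is finite, because $\Omega=e^t\omega$ and $T$ is polynomial. The other two are uniformly bounded by \eqref{cacc}. For fixed $x$, the function $\rho F$ is non-decreasing in $t$. Integrating by parts in $t$, we obtain
$$\int_X\left(\int_\R\vartheta'(t-w(x))\,d_t(\rho F)\right)d\mu(x)\leq C.$$
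The choice $\vartheta'\geq1/(3K+2)$ on $[\tau-2K,\tau+K]$ gives \eqref{flux}.

\medskip
{\em Step 4: conclusion.} Suppose there are $F_j$ as in the statement with
$$d_j=\sup_t\big(S_{F_j}(t+1)-S_{F_j}(t)\big)\ra\infty.$$
Choose $\tau_j$ where the increment is at least $d_j/2$. By \eqref{harn}, $\tau_j\to-\infty$. Put
$$G_j(x,t)=d_j^{-1}\big(F_j(x,t+\tau_j)-S_{F_j}(\tau_j)\big).$$
For $k\in\Z$ we have $|S_{G_j}(k)|\leq|k|$. For large $j$ we may apply \eqref{harn} to the function $F_j(x,t+\tau_j+k)-S_{F_j}(\tau_j+k+b)$. This gives
$$\|G_j-S_{G_j}(k)\|_{L^2(X\times[k,k+1])}\leq C,$$
with $C$ independent of $k$. A subsequence of $G_j$ thus converges weakly in $L^2_{\rm loc}$. The limit $G_\infty$ is non-decreasing in $t$, satisfies $dd^cG_\infty\geq0$, and on each $X\times[k,k+1]$ is within $L^2$-distance $C$ of a constant $c_k$.

Let $Z\subset X$ be the set where the density of $\mu$ is positive. It has positive volume, and \eqref{flux} shows that $G_\infty$ is independent of $t$ on $Z\times\R$. Hence the $c_k$ are bounded, and the monotone limits of $G_\infty$ as $t\to\pm\infty$ lie in $L^2(X)$. They are psh on the compact manifold $X$, hence constant, and they agree on $Z$. So $G_\infty$ is a constant $c$.

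Since $G_j\leq0$ for $t\leq0$, we have $c\leq0$. On the other hand, there are points $x_j$ with $G_j(x_j,t)\geq\frac12$ for all $t\in[1,2]$. Apply the mean value inequality on a ball of fixed radius in the leaf through $(x_j,t)$, and average over $t\in[1,2]$. In the limit $c\geq\frac12$, a contradiction. \qed

\head{Lemma 3.} {\em There is a psh function $\Phi$ on $\tX$ such that $0\leq\Phi\leq C(1+\phi_+)$ and $(dd^c\Phi)^n\neq0$. Here $\phi_+=\max(\phi,0)$.}

\head{Proof.} Fix an integer $R\geq1$ and a number $A\geq0$. For $s\in\R$, let $f_s$ be the largest $e^s\Omega$-psh function on $\tX$ which is $\leq0$ everywhere and $\leq-A$ on the open set $\{\phi+s<-R\}$. It is non-decreasing and right-continuous in $s$, and $f_s\circ\gamma=f_{s+\log\chi(\gamma)}$. So $f_s=F\circ\iota_s$ for some $F\in\cP$. We have $-A\leq F\leq0$, with $F=-A$ on $\{t<-R\}$. By (A3), the measure $\MA(F)=(\Omega+dd^cF)^n$ vanishes on $\{F<0,\ t>-R\}$.

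As a function of $A$, the number $S_F(0)$ is $1$-Lipschitz, vanishes at $A=0$, and tends to $-\infty$ by \eqref{harn}. Choose $A=A_R$ so that $S_F(0)=-2$. We claim that
\begin{equation}\label{mass}
\int_{\{-R-1<t\leq-R\}}\MA(F)\ \geq\ c_0:=\int_{\{-1<t<0\}}\Omega^n.
\end{equation}

Let $g(t)$ be smooth and non-increasing, equal to $-1$ for $t\leq K$, tending to $-\infty$, and with $|g'|,|g''|\leq1$. If $K>0$ is large, $g$ is $\Omega$-psh. The function $F'=\max(F,g)$ equals $-1$ for $t\leq0$, and equals $F$ for $t\geq K'$, say. Both $F$ and $F'$ are constant for $t<-R$. By Stokes' formula, $\MA(F)$ and $\MA(F')$ have the same mass on $W=\{-R-1<t<K'+1\}$. By (A2),
$$\MA(F')\geq{\bf 1}_{\{F\geq g\}}\MA(F)+{\bf 1}_{\{t<0\}}\Omega^n.$$
Thus $\MA(F)$ has mass at least $c_0$ on $W\cap\{F<g\}$. As $F<0$ there, this mass lies in $\{t\leq-R\}$, which proves \eqref{mass}.

Now put $V_R(x,t)=F(x,t-R)+A_R$. This function is $e^{-R}\Omega$-psh and vanishes for $t<0$. By Lemma 2,
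$$0\leq V_R\leq C_0(t_++2).$$
The measure $m_R={\bf 1}_{\{t\leq0\}}(e^{-R}\Omega+dd^cV_R)^n$ has mass at least $c_0$ on $X\times[-1,0]$. For each $s$, the decreasing limit
$$\Phi_s=\lim_{j\to\infty}\Big(\sup_{R\geq j}V_R\circ\iota_s\Big)^*$$
is psh, has the required growth, and vanishes on $\{\phi+s<0\}$. For almost every $s$, the number $-s$ is a regular value of $\phi$. Then $\Phi_s$ vanishes on $\{\phi+s\leq0\}$, because a segment is not thin at its endpoints.

Suppose that $(dd^c\Phi_s)^n=0$ for all $s$. For almost every $s$, (A2) and (A4) give
$$\iota_s^*m_R\leq\big(e^{s-R}\Omega+dd^c\max(V_R\circ\iota_s,\Phi_s)\big)^n\ra(dd^c\Phi_s)^n=0.$$
The masses are locally bounded, uniformly in $R$ and locally uniformly in $s$. By dominated convergence, the mass of $m_R$ on $X\times[-1,0]$ tends to $0$, a contradiction. \qed

\head{Lemma 4.} {\em There are $x_0\in\tX$ and $k_0>0$ such that the holomorphic $n$-forms $F$ on $\tX$ with $\int_\tX|F|^2e^{-2k_0\phi_+}<\infty$ generate the $1$-jets of $K_\tX$ at $x_0$.}

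\head{Proof.} The usual $L^2$ argument needs two changes: $\Phi$ is not known to be strictly psh on any open set, and $\Omega$ is not complete.

\medskip
{\em Step 1: the weight.} By (A3) and a small perturbation, there are coordinate balls $B\Subset B_1$, a point $x_0\in B$, a number $\epsilon>0$ and a bounded psh function $v$ on $B_1$ with
$$dd^cv\geq\epsilon\,dd^c|z|^2,\qquad v\leq\Phi-\epsilon\ \text{ on }B_1\setminus B,\qquad v(x_0)>\Phi(x_0).$$
Centre the coordinates at $x_0$. Choose $a$ with $\Phi(x_0)<a<v(x_0)$, and a ball $B_0\Subset B$ around $x_0$ with $\Phi<a$ on $\bar B_0$. Take $M$ so large that $\sup v-a-M|z|^2\leq-1$ outside $B_0$, and put
$$h=v-a-M|z|^2,\qquad 3\delta=h(x_0)>0.$$
Choose $\epsilon_1>0$ such that $v+\epsilon_1h$ is psh, and let $c=\epsilon_1\delta/2$. Then choose $\epsilon_2>0$ such that $\epsilon_2e^{\sup v-a}\leq\min(\epsilon/2,\,\epsilon/M,\,c)$. In particular
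\begin{equation}\label{curv}
dd^c(v+\epsilon_2e^h)\geq\epsilon_2e^h\,dh\wedge d^ch.
\end{equation}
Let $\Psi=\max(\Phi,v+\epsilon_2e^h)$ on $B_1$, and $\Psi=\Phi$ elsewhere. Then $\Psi$ is psh, $\Psi\geq v$ on $B_1$, and $\Psi(x_0)\leq v(x_0)+c$.

Below, $C$ does not depend on $k\geq1$. By (B3), there is a holomorphic function $P$ on $B_0$ with $P(x_0)=1$ and
\begin{equation}\label{ot}
\int_{B_0}|P|^2e^{-k(v+\epsilon_1h)}\leq Ce^{-k(v+\epsilon_1h)(x_0)}.
\end{equation}
It follows that
$$I:=\int_{B_0\cap\{h\leq2\delta\}}|P|^2e^{-kv}\leq Ce^{-k(\Psi(x_0)+c)}.$$
For $Q\in\{1,z_1,\dots,z_n\}$, the $n$-form $a_Q=\lambda(h/\delta-1)\,QP\,dz$ has compact support in $B_0$. In Step 3 we find a holomorphic $n$-form $F_Q$ with
\begin{equation}\label{sol}
\int_\tX|F_Q-a_Q|^2e^{-k\Psi}\leq CI.
\end{equation}

This will prove the lemma. Indeed, $F_Q$ has the required growth by Lemma 3. By upper semicontinuity, there is a fixed ball around $x_0$ on which $\Psi$ and $v+\epsilon_1h$ exceed their values at $x_0$ by at most $c/4$. On this ball, $\int|F_Q-QP\,dz|^2\leq Ce^{-kc/2}$ by \eqref{sol}, and $\int|P|^2\leq Ce^{kc/4}$ by \eqref{ot}. So the $1$-jets of $F_Q$ and $QP\,dz$ at $x_0$ differ by $O(e^{-kc/4})$, while $dP(x_0)=O(e^{kc/8})$. The determinant of the $1$-jets of the $F_Q$ therefore tends to $1$ as $k\to\infty$.

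\medskip
{\em Step 2: a substitute for completeness.} We construct open sets $M_j\Subset\tX$, eventually containing any compact set, K\"ahler forms $\Omega_j\geq\Omega/2$ near $\bar M_j$, and functions $\rho_j\in C_c^\infty(M_j,[0,1])$, such that
\begin{equation}\label{cut}
\Omega_j\to\Omega\ \text{ weakly},\qquad \rho_j\to1\ \text{ locally in measure},\qquad \sup|d\rho_j|_{\Omega_j}\to0.
\end{equation}

Since $p^*\omega$ is complete, there are cut-off functions $\rho_j'$, eventually equal to $1$ on any compact set, with $|d\rho_j'|_\omega\leq e^{-j}/j$. Thus $|d\rho'_j|_\Omega\leq1/j$ on $\{\phi\geq-2j\}$. Let $M_j$ contain the support of $\rho_j'$. The psh function $\max(u/j,-2)$ equals $-2$ on $\{\phi\leq-2j\}$, and is $O(1/j)$ in $L^1_{\rm loc}$. By (A5), it has a smooth approximation $u_j$ near $\bar M_j$ such that $u_j<-1$ on $\{\phi\leq-2j\}$, $\sqrt j\,(e^{u_j}-1)\to0$ in $L^1_{\rm loc}$, and
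$$\Omega_j:=\Omega+\sqrt j\,dd^ce^{u_j}\geq\tfrac12\Omega+\sqrt j\,e^{u_j}du_j\wedge d^cu_j.$$
Then $\rho_j=\rho_j'\,\lambda(2u_j+2)$ satisfies \eqref{cut}.

\medskip
{\em Step 3: proof of \eqref{sol}.} Fix $k$ and $Q$. By (A5), choose smooth $\Phi_j\geq\Phi$ near $\bar M_j$, converging to $\Phi$ in $L^1_{\rm loc}$, with $dd^c\Phi_j\geq-\Omega/j$ and $\Phi_j<a$ on $\bar B_0$. Let $v_j\downarrow v$ be convolutions, and put $h_j=v_j-a-M|z|^2$. They satisfy \eqref{curv}. As $\Phi_j$ is continuous, we can take the radii so small that $v_j+\epsilon_2e^{h_j}<\Phi_j$ on a fixed compact shell around $B$ in $B_1$.

Let $\Psi_j$ be a regularized maximum of these two functions inside the shell, and $\Phi_j$ outside. With small regularization parameters, $\Psi_j\to\Psi$ in $L^1_{\rm loc}$, the $\Psi_j$ are locally uniformly bounded, and
\begin{equation}\label{curvj}
dd^c\Psi_j\geq-\Omega/j+\epsilon_2\,{\bf 1}_{\{h_j\geq\delta\}}\,dh_j\wedge d^ch_j.
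\end{equation}
Here we used that $v_j>\Phi_j+\delta$ on $\{h_j\geq\delta\}$.

Put $g_j=\db\big(\lambda(h_j/\delta-1)QP\,dz\big)$. Since $v\in W^{1,2}_{\rm loc}$, we have $g_j\to\db a_Q$ in $L^2$. Also $g_j=\db h_j\wedge b_j$, where $b_j$ is supported in $\{\delta\leq h_j\leq2\delta\}\subset\{h\leq2\delta\}$.

We work in $L^2(M_j,\Omega_j,e^{-k\Psi_j})$, where $\|b_j\|^2\leq CI$. Let $\xi$ be an $(n,1)$-form in the domain of $\db^*$, and let $\xi'$ be its projection to $\ker\db$. Then $\db^*\xi'=\db^*\xi$ and $\langle g_j,\xi\rangle=\langle g_j,\xi'\rangle$. Apply (B4) to $\rho_j\xi'$. By \eqref{cut} and \eqref{curvj},
$$|\langle g_j,\rho_j\xi'\rangle|\leq C\sqrt I\,\|\db^*\xi\|+o(1)\|\xi\|\qquad(j\to\infty).$$
The $L^2$ norm of an $(n,1)$-form decreases when the metric increases, so $\|(1-\rho_j)g_j\|\to0$. The same bound therefore holds for $|\langle g_j,\xi\rangle|$. By the Hahn--Banach theorem,
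$$g_j=\db f_j+r_j,\qquad \|f_j\|^2\leq CI,\qquad\|r_j\|\to0.$$
On a compact set, the $L^1$ norm of $r_j$ for $\Omega$ is at most a constant times $\|r_j\|\,(\int\Omega_j\wedge\Omega^{n-1})^{1/2}$, and this tends to $0$. A weak limit $f$ of the $f_j$ thus satisfies $\db f=\db a_Q$, and $F_Q=a_Q-f$ satisfies \eqref{sol}. \qed

Call a character $\varrho:\Gamma\ra\C^*$ {\em admissible} if $|\varrho|$ is a real power of $\chi$. Let $\cM$ be the group of non-zero meromorphic functions $g$ on $\tX$ such that $g\circ\gamma=\varrho(\gamma)g$ for an admissible $\varrho$. If there is a meromorphic function $\zeta$ on $\tX$ with $\zeta\circ\gamma=\zeta+\log\chi(\gamma)$, fix one; otherwise put $\zeta=0$. The forms $dg/g$ and $d\zeta$ descend to $X$.

\head{Lemma 5.} {\em The forms $dg/g$, $g\in\cM$, and $d\zeta$ span the cotangent space of $X$ at a general point.}

\head{Proof.} Call a {\em chain} a polynomial $f(\tau)$, whose coefficients are holomorphic $n$-forms on $\tX$, such that
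$$\gamma^*f(\tau)=\varrho(\gamma)\,f(\tau+\log\chi(\gamma))$$
for an admissible $\varrho$. We first show that the coefficients of chains generate the $1$-jets at $x_0$. Let $\ell$ be a linear form on these jets which kills all such coefficients. We extend it to smooth $(n,0)$-forms by using their values and $(1,0)$-derivatives. It suffices to prove that $\ell(F)=0$ for every $F$ as in Lemma 4.

Identify $\Gamma$ with $\Z^r$. Choose a smooth $\psi:\tX\ra\R^r$ with $\psi\circ\gamma=\psi+\gamma$. For $y\in[0,2\pi]^r$ and $z\in\C$, consider the transform
$$H_{y,z}=\sum_{\gamma\in\Gamma}e^{-iy\cdot\gamma}\chi(\gamma)^{-z}\,\gamma^*H$$
of a form $H$ on $\tX$. It is a Fourier series in $y$ with mean value $H$, and it is automorphic for the character $e^{iy\cdot\gamma}\chi(\gamma)^z$. Division by $e^{iy\cdot\psi+z\phi}$ identifies such automorphic forms with forms on $X$. On $(n,0)$-forms, $\db$ becomes
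$$A(y,z)=\db+(iy\cdot\db\psi+z\,\db\phi)\wedge\ :\ W^{l+1,2}(X)\ra W^{l,2}(X),$$
where we fix $l>n+1$. These operators have closed range. By \eqref{van} and (B5), for each $y$ they are injective for $z$ outside a discrete set.

Write $F^+=\lambda(\phi)F$, $F^-=F-F^+$ and $H=\db F^-=-\db F^+$. By Cauchy's estimates and Parseval's identity, the transforms $F^-_{y,z}$, $F^+_{y,z}$ and $H_{y,z}$ are holomorphic in $z$ on $\{\Re z<0\}$, $\{\Re z>k_0\}$ and $\C$ respectively. Their values are square integrable functions of $y$, in any Sobolev norm on $X$. Expanding in power series, we see that they are holomorphic in $z$ for almost every fixed $y$, and that $\sup_{|z|\leq K}\|H_{y,z}\|$ is integrable in $y$ for every $K$.

For such $y$, (B5) gives a meromorphic family $f_y(z)$ on $\C$, with the same automorphy, such that
$$\db f_y(z)=H_{y,z},\qquad f_y(z)=F^-_{y,z}\ \text{ for }\Re z<0,\qquad f_y(z)=-F^+_{y,z}\ \text{ for }\Re z>k_0.$$
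At a pole $z_0$, the polynomial $\Res_{z=z_0}e^{(z-z_0)\tau}f_y(z)$ is a chain. Its coefficients are those of the polar part, up to factorials. Hence $\ell(f_y(z))$ is entire.

Given $y_0$, there are arbitrarily large circles $|z|=K$ on which $A(y_0,z)$ is injective. On such a circle, $A(y,z)$ is uniformly bounded below for $y$ near $y_0$. By the maximum principle, $|\ell(f_y(z))|\leq C\sup_{|z'|\leq K}\|H_{y,z'}\|$ inside the circle. By compactness of $[0,2\pi]^r$, the mean value of $\ell(f_y(z))$ over $y$ is therefore an entire function of $z$. It equals $\ell(F^-)$ on one half-plane and $-\ell(F^+)$ on the other. So $\ell(F)=0$, as claimed.

Now let $f_*\neq0$ be the leading coefficient of some chain. It is automorphic. If a chain $\sum f_j\tau^j$ has degree $d\geq1$, then $f_{d-1}/(d\cdot f_d)$ transforms as required of $\zeta$, so $\zeta\neq0$. In all cases, for any chain $f$, the coefficients of $f(\tau-\zeta)/f_*$ lie in $\cM\cup\{0\}$. So the coefficients of $f(\tau)/f_*$ are polynomials in $\zeta$ and in elements of $\cM$. By the statement on jets, $n$ of them have generically independent differentials. \qed

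\head{Proof of the Theorem.} Let $\pi:\hat X\ra B$ be an algebraic reduction. Thus $\hat X$ is a smooth modification of $X$, $B$ is a projective manifold, $\pi$ has connected fibres, and every meromorphic function on $\hat X$ comes from $B$. Since $X$ is not Moishezon, the general fibre $F$ has dimension $k\geq1$. There are three assertions to establish.
\begin{enumerate}
\item[{\bf 1)}] We have $k=1$. For some $g\in\cM$, the form $\alpha=dg/g$ is holomorphic and non-zero on $F$. The Lee form is not exact on $F$.
\item[{\bf 2)}] An elliptic curve $E$ acts meromorphically on $X$, and its general orbits are the general fibres of $\pi$.
\item[{\bf 3)}] After contracting an analytic subset of $X$ to finitely many points, one obtains a Vaisman manifold on which $E$ acts holomorphically.
\end{enumerate}

We start with {\bf 1)}. By Lemma 5, we can choose $\alpha_1,\dots,\alpha_k$ among the forms $dg/g$ and $d\zeta$ such that $\Upsilon=\alpha_1\wedge\dots\wedge\alpha_k|_F$ is not zero. Let $\beta\neq0$ be a rational form of top degree on $B$. The quotient
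$$(\alpha_1\wedge\dots\wedge\alpha_k\wedge\pi^*\beta)^m/\eta$$
is a meromorphic function on $\hat X$, so it is constant on $F$. As $\eta$ is holomorphic, so is $\Upsilon$.

If $d\zeta$ occurs among the $\alpha_i$, let it be $\alpha_1$. Write the other forms as $\alpha_i=dg_i/g_i$, with $|g_i\circ\gamma|=\chi(\gamma)^{x_i}|g_i|$. Consider the following cases:
\begin{itemize}
\item If $\alpha_1=d\zeta$, put $\ell=\Im\zeta$.
\item If not, and some $x_i$ is zero, renumber so that $x_1=0$ and put $\ell=\log|g_1|^2$.
\item If neither holds and $k\geq2$, put $\ell=\log|g_1|^2-(x_1/x_2)\log|g_2|^2$.
\end{itemize}
In each case $\ell$ is $\Gamma$-invariant. It is a smooth real function on $F$ off the poles of the $\alpha_i$, and $\partial\ell\wedge\alpha_2\wedge\dots\wedge\alpha_k=c\Upsilon$ with $c\neq0$.

After a modification of $F$, these poles lie in a normal crossing divisor $\{\varsigma=0\}$. Put $\rho_\epsilon=\lambda(2+\epsilon\log\|\varsigma\|^2)$. Stokes' formula gives
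$$0=\int_F\partial(\rho_\epsilon\arctan\ell)\wedge\alpha_2\wedge\dots\wedge\alpha_k\wedge\bar\Upsilon
=c\int_F\rho_\epsilon\,\frac{\Upsilon\wedge\bar\Upsilon}{1+\ell^2}+O(\epsilon).$$
Indeed, $\partial\log\|\varsigma\|^2\wedge\alpha_2\wedge\dots\wedge\alpha_k$ has only logarithmic poles, so it is integrable. Letting $\epsilon\to0$, we get $\Upsilon=0$, a contradiction.

So none of the three cases occurs, which means that $k=1$ and $\alpha=\alpha_1=dg/g$. If $\theta$ were exact on $F$, then $\log|g|$ would be a harmonic function on $F$, and $\alpha|_F$ would vanish. This proves {\bf 1)}, and in particular $a(X)=n-1$.

\medskip
We turn to {\bf 2)}; compare \cite{ovv26} for the isotriviality. By \cite[Theorem 12.4]{ue}, the one-dimensional general fibres of an algebraic reduction are elliptic. Let $B^\circ\subset B$ be a Zariski open set over which $\pi$ is smooth and $\alpha$ has no poles. The periods of $\alpha$ on these fibres vary continuously in a countable set. So they form a fixed lattice $\Lambda$, and integration of $\alpha$ gives a simply transitive action of $E=\C/\Lambda$ on each fibre over $B^\circ$.

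Let $W$ be a smooth model of the main component of $\hat X\times_B\hat X$, with projections $p_1,p_2$. We may assume that its part $W^\circ$ over $B^\circ$ is the complement of a normal crossing divisor. The difference map $\delta:W^\circ\ra E$ satisfies $d\delta=p_2^*\alpha-p_1^*\alpha$, and this form has at most logarithmic poles.

Take a small disc transverse to the boundary at a general point, and pull $\pi$ back to it. The resulting elliptic surface has two sections, given by $p_1$ and $p_2$. The first identifies it, over the punctured disc, with the product with $E$. By Kodaira's classification of singular fibres \cite[Chapter V]{bhpv}, its relatively minimal model is the product over the whole disc. The second section then shows that $\delta$ extends over the disc. Hence $d\delta$ has no residues, and $\delta$ extends holomorphically to $W$. The map $(p_1,\delta):W\ra\hat X\times E$ is bimeromorphic, so $p_2$ defines a meromorphic action $X\times E\dashrightarrow X$.

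\medskip
It remains to prove {\bf 3)}. By the flattening theorem \cite{hi}, there is a smooth modification $q:X'\ra X$ such that the graph $\cG\subset X'\times E\times X$ of the action has one-dimensional fibres over $X'$. Each curve $\{y\}\times E$ then contains only finitely many points of indeterminacy. Restriction to it defines a holomorphic map $f_y:E\ra X$. Integrating over loops which avoid these points, we see that the class of $f_y^*\theta$ does not depend on $y$. By {\bf 1)}, it is not zero.

The fibres of $\cG\ra X'\times E$ are connected, so they are points or curves in $X$. Let $\Sigma\subset X$ be the union of these curves; it is analytic. On a resolution of $\cG$, the Lee class comes from $X'\times E$. So the components of these curves are {\em $\theta$-trivial}, in the sense of (C1). By (C2), applied to the components of the exceptional locus of $\cG$, all components of $\Sigma$ are $\theta$-trivial. Consequently:
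\begin{itemize}
\item $f_y^{-1}(\Sigma)$ is finite for every $y$;
\item the map $(y,e)\mapsto f_y(e)$ is holomorphic near each point where $f_y(e)\notin\Sigma$;
\item $f_y(0)=q(y)$, unless both points lie in $\Sigma$.
\end{itemize}

Let $Y$ be the set of maps $\{f_y\mid y\in X'\}$. It is stable under translations of $E$. Indeed, given $y$ and $e$, choose general points $y_j\to y$. Then $f_{y_j}(\cdot+e)=f_{y'_j}$ for some $y_j'$, and $f_y(\cdot+e)=f_{y'}$ for any limit point $y'$ of the $y_j'$.

Let $x\notin\Sigma$. For small $e$, the holomorphic map $y\mapsto f_y(e)$ sends the compact connected set $q^{-1}(x)$ into a coordinate ball, so it is constant. Hence there is exactly one $f^x\in Y$ with $f^x(0)=x$. Thus, for each $e\in E$, evaluation at $e$ is a bijection
$$U_e=\{f\in Y\mid f(e)\notin\Sigma\}\ra X\setminus\Sigma.$$
The transition maps $x\mapsto f^x(e'-e)$ are holomorphic on open sets, and any two points of $Y$ lie in a common $U_e$. These charts make $Y$ a Hausdorff complex manifold, on which $E$ acts holomorphically with one-dimensional orbits. The surjection $X'\ra Y$ is holomorphic. So $Y$ is compact and bimeromorphic to $X$, and it contains $U_0\cong X\setminus\Sigma$.

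The set $Y\setminus U_0$ is the image of $q^{-1}(\Sigma)$, so its components are $\theta$-trivial. Suppose one of them, $V$, has positive dimension. Since every orbit meets $U_0$, the action defines a meromorphic map $E\times V\dashrightarrow X$. It is generically finite on $\{e\}\times V$ for general $e$. The Lee class vanishes on these fibres, but not in the direction of $E$. This contradicts (C2). So $Y\setminus U_0$ is finite. The map $X'\ra Y$ is then constant on all fibres of $q$. It descends to a holomorphic map $X\ra Y$, which is an isomorphism over $U_0$.

Next we put an LCK metric on $Y$, by the argument of \cite{mi}. The Lee class comes from $Y$, so $\omega$ is conformal to a K\"ahler form over a ball around a point of $Y\setminus U_0$. The direct image of this form has a psh potential $P$, smooth and strictly psh off the centre. Its convolutions are strictly psh and converge smoothly to $P$ on an annulus. Gluing one of them to $P$ by a cut-off function gives a K\"ahler form on the ball, unchanged near the boundary. So $Y$ is strict LCK.

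Finally we use Istrati's criterion \cite[Proposition 3]{is}. It says that if a compact torus of biholomorphisms of a compact strict LCK manifold has Lie algebra $\mathfrak t$ with $\mathfrak t\cap J\mathfrak t\neq0$, then the manifold has a Vaisman metric, and $\mathfrak t\cap J\mathfrak t$ is spanned by $\theta^\sharp$ and $J\theta^\sharp$. Applied to $E$, it shows that $Y$ is Vaisman and quasi-regular. \qed

\head{Proof of Corollary 1.} The components of a general fibre map to positive-dimensional subvarieties of $Y$. These are unions of $E$-orbits by \cite{ts}. So $Y\dashrightarrow B$ is constant on general orbits, and it factors through the projective variety $Y/E$. \qed

\head{Proof of Corollary 2.} A GCK manifold has even $b_1$. If the metric is strict, the manifold is not of K\"ahler type and $b_1(X)=b_1(Y)$ is odd. \qed

\head{Proof of Corollary 3.} By \cite{hi}, the map $X\ra Y$ is dominated by a sequence of blow-ups of $Y$ with smooth centres. So each of its non-trivial fibres contains a rational curve. Moreover, $K_X$ is the sum of the pull-back of $K_Y$ and of the Jacobian divisor, which is effective and exceptional. If $K_X$ is nef, this divisor vanishes by the negativity lemma \cite[Lemma 3.39]{km}. In both cases $X=Y$. \qed

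\section{Appendix on plurisubharmonic functions, $L^2$ estimates and fibrations}

\noindent{\bf A.} For (A1)--(A4), see \cite{bt,gz}. Statements (A2)--(A5) concern locally bounded psh functions. By adding local potentials, (A2)--(A4) apply to $\Omega$-psh functions as well.
\begin{itemize}
\item[(A1)] Let $B'\Subset B$ be balls, and let $v\leq0$ be quasi-psh on $B$ with a fixed lower bound for $dd^cv$. Then $\|v\|_{L^r(B')}\leq C_r(1+|v(x)|)$ for every $x\in B'$ and every finite $r$.
\item[(A2)] A locally bounded psh function $v$ lies in $W^{1,2}_{\rm loc}$, and the local mass of $(dd^cv)^n$ is bounded in terms of $\sup|v|$. One has $(dd^c\max(v,v'))^n\geq{\bf 1}_{\{v\geq v'\}}(dd^cv)^n$.
\item[(A3)] For any relatively compact coordinate ball $B$, there is a psh function $\hat v\geq v$, equal to $v$ outside $B$, with $(dd^c\hat v)^n=0$ on $B$.
\item[(A4)] If $v\leq v_j\leq v_j'$ are psh and $v'_j\downarrow v$, then $v_j\to v$ in capacity, and $(dd^cv_j)^n\to(dd^cv)^n$ weakly.
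\item[(A5)] On any relatively compact open subset of a Hermitian manifold $(M,\omega)$, the function $v$ is the decreasing limit of smooth functions $v_j$ with $dd^cv_j\geq-\epsilon_j\omega$, where $\epsilon_j\to0$ \cite[Theorem 2]{bk}.
\end{itemize}

\noindent{\bf B.} For (B1) and (B4), see \cite[Chapters VII, VIII]{de}.
\begin{itemize}
\item[(B1)] Let $M$ be Stein, with a K\"ahler form $dd^cP$, where $P$ has oscillation at most $\delta$. Every $\db$-closed square integrable $(n,1)$-form $g$ with values in a unitary flat line bundle equals $\db f$, with $\|f\|^2\leq C\delta\|g\|^2$ and $C$ universal. This is the H\"ormander--Demailly estimate for the weight $P/\delta$.
\item[(B2)] Let $N$ and $\Delta$ be as in Section 2. Square integrable holomorphic $N$-valued forms on the complement of $\Delta$ in a ball extend across $\Delta$. On a log resolution of $\Delta$, square integrability means divisibility by a fixed monomial. Hence their squared norms are locally in $L^{1+\epsilon}$ for some $\epsilon>0$. Also, an $L^2$-bounded family of them is dominated on smaller balls by one integrable density, so it is relatively compact in $L^2$ there.
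\item[(B3)] If $v$ is psh on a ball $B$ and $v(x_0)>-\infty$, there is a holomorphic function $P$ with $P(x_0)=1$ and $\int_B|P|^2e^{-v}\leq Ce^{-v(x_0)}$, where $C$ depends only on $B$ \cite{oht}.
\item[(B4)] For a compactly supported $(n,1)$-form $\xi$ on a K\"ahler manifold with a smooth weight $e^{-\Psi}$, one has $\langle[i\partial\db\Psi,\Lambda]\xi,\xi\rangle\leq\|\db\xi\|^2+\|\db^*\xi\|^2$. Here $\Lambda$ is contraction with the K\"ahler form. A term $i\partial h\wedge\db h$ in the curvature contributes $|(\db h\wedge)^*\xi|^2$ to the integrand.
\item[(B5)] (Analytic Fredholm theorem.) Consider an entire family of operators on a Hilbert space, each differing from the identity by a compact operator. If it is invertible at one point, its inverse is meromorphic.

In particular, let $A(z)=A_0+zA_1$ with $A_1$ compact, and suppose that some $A(z_1)$ has a bounded left inverse $A'$. Then $(A'A(z))^{-1}A'$ is a meromorphic left inverse of $A(z)$. So $A(z)$ is injective outside a discrete set. Moreover, if $g(z)$ is entire, a holomorphic solution of $A(z)f(z)=g(z)$ on an open set extends to a unique meromorphic solution on $\C$.
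\end{itemize}

\noindent{\bf C.} The group $H^1$ is a bimeromorphic invariant of compact complex manifolds, so the Lee class is defined on every smooth model of $X$. Pull-back on $H^1$ by a surjective holomorphic map of compact manifolds is injective.
\begin{itemize}
\item[(C1)] Call a compact irreducible subvariety {\em $\theta$-trivial} if the Lee class vanishes on a resolution of it. By the remarks above, this property passes to irreducible subvarieties. Under a surjective holomorphic map compatible with the Lee classes, the source has it if and only if the target does.
\item[(C2)] The lemma on fibrations of \cite{ovv13,opv,apv} holds in the following form. Let $W$ be a compact connected complex manifold, with holomorphic maps $a:W\ra X$ and $b:W\ra W'$. Suppose that the components of the general fibre of $b$ have dimension $d>0$, and that on them $a$ is generically finite and $a^*\theta$ is exact. Then $a^*\theta$ is exact on $W$.

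Indeed, after Stein factorization, $b$ restricts to a smooth fibre bundle with connected fibres on a Zariski open set $W^\circ\subset W$. Each fibre lifts to $\tX$, and the integral of $\Omega^d$ over the lift is positive and locally constant in the family. Transport along a loop $\gamma$ in $W^\circ$ multiplies it by $\chi(a_*\gamma)^d$. So $\chi\circ a_*$ is trivial on $\pi_1(W^\circ)$, which surjects onto $\pi_1(W)$.
\end{itemize}

\end{document}
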